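\documentclass[12pt,oneside]{amsart}

\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\pinf}{\partial ^\infty}
\newcommand{\eps}{\varepsilon}

\title{Reading growth from the boundary at infinity and applications to Coxeter groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]

\theoremstyle{remark}
\newtheorem*{Rmk}{Remark}

\begin{document}

\begin{abstract}
We disprove Dranishnikov's rigidity conjecture, which asserts that
isomorphic Coxeter groups have homeomorphic boundaries. More precisely, we
show that the boundary of the Davis complex can be changed by (1) blowing up
a dihedral subgroup, and (2) performing a single diagram twist. The proof
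builds Coxeter groups for which the topology of the boundary determines the
growth rate of a certain subgroup. As a further application, we find a
one-ended right-angled Coxeter group with a continuum of pairwise
non-homeomorphic CAT(0) boundaries, all of them locally connected. This group
has no splitting over a small subgroup, and infinitely many of its boundaries
come from cube complexes. This answers three questions of Ruane and Wise.
\end{abstract}

\maketitle

\section{Introduction.}

A group acting geometrically on a CAT(0) space $X$ also acts on the boundary
at infinity $\pinf X$, and one would like to treat this compactum as an
invariant of the group. Two results mark out how far this is possible:
(1) the boundary is independent of $X$ if the group is $\delta$-hyperbolic,
or has isolated flats \cite{HK}, and (2) Croke and Kleiner \cite{CK1} found a
group acting geometrically on two spaces with non-homeomorphic boundaries.

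Coxeter groups are a natural test case, since each of them comes with a
preferred CAT(0) space once its generators are chosen. We begin by recalling
this space.

\begin{Def}
Let $(W,S)$ be a Coxeter system, with $S$ finite. For $T\subset S$, the
subgroup $W_T$ generated by $T$ is called {\it special}. The {\it Davis
complex} has the Cayley graph of $(W,S)$ as its $1$-skeleton, and has one
cell for each coset of a finite special subgroup. Each cell is metrized as a
Euclidean Coxeter polytope with edges of length one. By Moussong's theorem
(see \cite{D}) the Davis complex is CAT(0), and we write $\pinf (W,S)$ for
its boundary.

When $W$ is right-angled, we also allow each generator to be assigned an
arbitrary positive {\it length}. The cubes then become boxes. The links do
not change, so the complex is still CAT(0).
\end{Def}

Dranishnikov's {\it rigidity conjecture} \cite{Dr} states that $\pinf (W,S)$
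depends, up to homeomorphism, only on the abstract group $W$ (see also
\cite{Ho} and the problem list \cite{K}). It holds in the cases covered by
(1) above. It also holds whenever $W$ determines its Coxeter diagram, for
instance when $W$ is right-angled \cite{R}. Our main result is that the
conjecture is false.

\begin{Thm}[Non-rigidity of Coxeter boundaries]\label{main}
\ 
\begin{enumerate}
\item For every $N\geq 1$, there is a group $W$ with Coxeter generating sets
$S^0,\ldots ,S^N$ whose boundaries $\pinf (W,S^j)$ are pairwise
non-homeomorphic.
\item There is a group $W$ with Coxeter generating sets $S,S'$ such that
$\pinf (W,S)$ is not homeomorphic to $\pinf (W,S')$, and such that $S'$ is
obtained from $S$ by conjugating a single generator. In particular, $S$ and
$S'$ define the same set of reflections.
\end{enumerate}
\end{Thm}

The move in part (2) is a diagram twist in the sense of \cite{BMMN}. For
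right-angled groups the diagram cannot be changed, but the lengths can, and
this has the same effect on the boundary:

\begin{Thm}[Changing one length]\label{racg}
There is a right-angled Coxeter system $(W,S)$, and a generator $s\in S$,
with the following property. Let $X_\lambda$ be the Davis complex in which
$s$ has length $\lambda$ and all other generators have length one. Then the
boundaries $\pinf X_\lambda$, for $\lambda>0$, are pairwise non-homeomorphic.
\end{Thm}

The Croke-Kleiner group splits over abelian subgroups, its boundaries are not
locally connected, and the two spaces in \cite{CK1} are distinguished by an
angle. The list \cite{K} asks whether each of these features is necessary.
Ruane asks if a one-ended CAT(0) group with locally connected boundary has a
unique boundary. Wise asks the same for a group with no splitting over a
small subgroup. Ruane also asks if the boundary is unique among actions on
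CAT(0) cube complexes. We know of no earlier answers. The group in Theorem
\ref{racg} gives a negative answer to all three questions:

\begin{Cor}[Local connectivity]\label{lc}
There is a one-ended CAT(0) group all of whose boundaries are locally
connected, and which has a continuum of pairwise non-homeomorphic boundaries.
\end{Cor}

\begin{Cor}[Small splittings]\label{small}
The group in Corollary \ref{lc} can be chosen so that every subgroup over
which it splits contains a non-abelian free group.
\end{Cor}

\begin{Cor}[Cube complexes]\label{cube}
The same group acts geometrically on infinitely many CAT(0) cube complexes
with pairwise non-homeomorphic boundaries.
\end{Cor}

Let us compare this with earlier work. Wilson \cite{W} showed that the
Croke-Kleiner group has uncountably many boundaries, and Mooney \cite{Mo}
found further examples among knot groups. Both arguments vary an angle.
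Varying lengths was known to affect the boundary in an {\it equivariant}
sense. Bowers and Ruane \cite{BR} observed that an equivariant quasi-isometry
between products of a tree and a line need not extend to the boundary. Croke
and Kleiner \cite{CK2} showed that, for graph manifolds, the action on the
boundary records length data. Equivariant non-uniqueness for right-angled
Coxeter groups was studied by Yamagata \cite{Y} and Qing \cite{Q}. These
results do not rule out a homeomorphism which ignores the group action.

To rule one out, we use an idea from Lafont's work on P-manifolds \cite{L}.
There, a space is glued from negatively curved manifolds, and separation
arguments show that any homeomorphism of boundaries at infinity must preserve
the pieces and the pattern in which they meet. A related principle underlies
the topologically rigid hyperbolic groups of Kapovich and Kleiner \cite{KK}.
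We will attach hyperbolic $3$-orbifolds to a product group, in such a way
that their pattern at infinity draws a Cayley graph.

Fix the triangulation $L$ of $S^2$ obtained from the icosahedron by cutting
each face into four triangles. It is flag, and has no induced $4$-cycle.
Three pairwise non-adjacent vertices of the icosahedron give three {\it
distinguished} vertices of $L$, at pairwise distance at least $3$.

\begin{Def}\label{marked}
Let $(B_1,S_1)$ be a Coxeter system, with $B_1$ non-trivial and virtually
free (possibly finite), and let $\Sigma_1\subset S_1$ be a possibly empty
subset. Introduce new involutions $t,u,e_1,e_2,e_3,x,y$, and set
\begin{gather*}
B=\langle t\rangle *\langle u\rangle *B_1,\qquad
E=\langle e_1\rangle *\langle e_2\rangle *\langle e_3\rangle ,\qquad
D=\langle x\rangle *\langle y\rangle ,\\
R=B\times E,\qquad Q=R*D.
\end{gather*}
Let $\Sigma=\{t,u,e_1,e_2,e_3\}\cup \Sigma_1$. Choose an injection
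$k:\Sigma\rightarrow \{2,3,\ldots\}$ taking $t,u,e_1,e_2,e_3$ to $2,3,4,5,6$
respectively. For each $r\in \Sigma$, take $k(r)$ copies of $L$, and identify
the distinguished vertices of each copy with $x,y,r$. Add the remaining
vertices of all these copies as new involutions, and declare two vertices
joined by an edge in a copy of $L$ to commute. The resulting Coxeter system
$(W,S)$ is called a {\it marked system}.

We give its Davis complex $X$ the usual metric, except that when $W$ is
right-angled, the elements of $S_1$ may have any lengths. For $g\in W$, let
$|g|$ be the distance in $X$ between the vertices $1$ and $g$. The {\it
growth rate} of $B$ is
$$h(X)=\inf \Big\{\tau >0 \ \Big| \ \sum_{b\in B}e^{-\tau |b|}<\infty \Big\}.$$
\end{Def}

All of the results above are deduced from the following:

\begin{Thm}[Growth is topological]\label{growth}
Let $X,X'$ be the Davis complexes of a pair of marked systems. If $\pinf X$
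is homeomorphic to $\pinf X'$, then $h(X)=h(X')$.
\end{Thm}

The paper is organized as follows. In Section 2, we prove Theorem
\ref{growth}. We locate all the $2$-spheres in $\pinf X$, and use their
intersections to turn a homeomorphism of boundaries into a bijection of
groups. Continuity at infinity then forces this bijection to asymptotically
preserve lengths on $B$. In Section 3, we compare growth rates to obtain
Theorems \ref{main} and \ref{racg}, and we prove the three corollaries. The
first two corollaries also use results of Mihalik, Ruane and Tschantz
\cite{MRT}, \cite{MT}, which are stated there.

\begin{Rmk}
(1) Any two boundaries of a CAT(0) group are shape equivalent, and Bestvina
has asked whether they are cell-like equivalent (see \cite{K}). Our invariant
says nothing about this question.

(2) We also do not know whether a single group can have one boundary which is
locally connected and another which is not.
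\end{Rmk}

\section{Recognizing growth in the boundary at infinity.}

Fix a marked system $(W,S)$ with Davis complex $X$. We refer to \cite{BH} and
\cite{D} for background. A coset $gW_T$ of a special subgroup spans a convex
subcomplex $X(gW_T)$, isometric to the Davis complex of $W_T$. Its boundary
is a closed subset of $\pinf X$, which we denote by $\Lambda (gW_T)$. Recall
also that $W_T\cap W_{T'}=W_{T\cap T'}$.

For $r\in \Sigma$, put $H_r=\langle x,y,r\rangle =D*\langle r\rangle$. Then
$X(H_r)$ is a trivalent tree, and $\Lambda (H_r)$ is a Cantor set. The
special subgroup $M$ generated by a copy of $L$ will be called a {\it
marker}. By Andreev's theorem \cite{A}, $M$ is the reflection group of a
compact right-angled polyhedron in $\mathbb H^3$. So $X(M)$ is
$\delta$-hyperbolic, and $\Lambda (M)$ is a $2$-sphere. Finally, $X(R)$ is
the metric product $X(B)\times X(E)$. As $B$ and $E$ are virtually free and
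not virtually cyclic, $\Lambda (R)$ is the join of two Cantor sets, and is
$1$-dimensional.

We will cut $X$ apart in two ways. First, $W$ is the fundamental group of a
star-shaped graph of groups. The central vertex group is $Q$, the other
vertex groups are the markers, and each marker is attached along the
corresponding $H_r$. Let $\mathcal T$ be the Bass-Serre tree. Every vertex
$v$ and every edge $\eps$ of $\mathcal T$ carries a coset, and hence a convex
subcomplex $X_v$ or $X_\eps$. We speak of {\it central} and {\it marker}
vertices; the two types alternate along any path.

An edge $\eps$ has two {\it sides} $X_\eps ^{\pm}$, namely the unions of the
$X_v$ over the two components of $\mathcal T-\eps$. They cover $X$ and
intersect in $X_\eps$. Since $X_\eps$ is convex, so are the two sides.
Considering rays based in $X_\eps$, we get
$$\pinf X=\pinf X_\eps ^-\cup \pinf X_\eps ^+, \qquad
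\pinf X_\eps ^-\cap \pinf X_\eps ^+=\pinf X_\eps .$$
In particular, a point of $\pinf X_v\cap \pinf X_w$ lies in $\pinf X_\eps$
for every edge $\eps$ between $v$ and $w$.

Secondly, $x$ and $y$ generate free factors of $Q$. So every edge of $X(Q)$
labelled $x$ or $y$ separates $X(Q)$. We call these the {\it cut edges}.
Deleting their interiors leaves the subcomplexes $X(qR)$, for $q\in Q$.

The proof of Theorem \ref{growth} now proceeds through five claims.

\vskip 5pt

\noindent {\bf Claim 1:} (a) Distinct edges $\eps,\eps'$ at a marker vertex
have $\pinf X_\eps \cap \pinf X_{\eps'}=\emptyset$. Moreover, there is a
constant $c$, depending only on $X$, such that any two geodesic segments from
$X_\eps$ to $X_{\eps'}$ come within distance $c$ of each other.

\noindent (b) Let $K$ be one of $Q$, $R$, $H_r$. Then distinct cosets $gK$
have disjoint sets $\Lambda (gK)$.

\noindent (c) If $r\neq r'$, then $\Lambda (gH_r)\cap \Lambda (g'H_{r'})$ is
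either empty, or equal to $\Lambda (g''D)$, where $g''D=gH_r\cap g'H_{r'}$.

\begin{proof}
Let $M$ be a marker attached along $H=H_r$, and let $m\in M-H$. We first
check that $H\cap mHm^{-1}$ is finite. We may assume that $m$ is a shortest
element of $HmH$. By Kilmoyer's theorem (see \cite[Chapter 2]{AB}),
$H\cap mHm^{-1}$ is then generated by $\{x,y,r\}\cap m\{x,y,r\}m^{-1}$. In a
right-angled group distinct generators are not conjugate, so this set
consists of generators commuting with $m$. Such a generator commutes with
every letter in a reduced word for $m$. The first letter is not $x$, $y$ or
$r$, and so is adjacent in $L$ to at most one of them. Hence
$H\cap mHm^{-1}$ has order at most two.

Fix $\rho>0$. The points of $X(H)$ within distance $\rho$ of $X(mH)$ fall in
a compact set modulo $H\cap mHm^{-1}$, and only finitely many double cosets
$HmH$ give any such points. So these points form a set of diameter at most
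some $c(\rho)$, independent of $m$. This gives the first part of (a).

For the second part, take $p,p'\in X_\eps$ and $q,q'\in X_{\eps'}$. The
quadrilateral they span lies in the $\delta$-hyperbolic marker space. So each
point of $[p,p']$ is within $2\delta$ of one of the other three sides, and
those within $2\delta$ of $[q,q']$ form a set of diameter at most
$c(2\delta)$. It follows that $[p,q]$ and $[p',q']$ are at distance at most
$c(2\delta)+4\delta+1$.

A path in $\mathcal T$ between distinct central vertices passes through a
marker vertex, so (a) gives (b) for $K=Q$. For the remaining statements we
may therefore work inside $X(Q)$. Distinct cosets of $R$ are separated by a
cut edge, which gives (b) for $K=R$.

Finally, suppose that $\xi\in \Lambda (gH_r)\cap \Lambda (g'H_{r'})$, and
take rays to $\xi$ in the trees $X(gH_r)$ and $X(g'H_{r'})$. The first ray
traverses infinitely many cut edges, and the second must traverse all but
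finitely many of these. So the two cosets intersect, and $\xi$ is in the
boundary of the intersection of the two trees. If $r=r'$ the cosets coincide.
If $r\neq r'$ they intersect in a coset of $D$.
\end{proof}

\noindent {\bf Claim 2:} The subspaces of $\pinf X$ homeomorphic to $S^2$ are
precisely the $\pinf X_v$, where $v$ is a marker vertex.

\begin{proof}
Let $Y\subset \pinf X$ be homeomorphic to $S^2$. For each edge $\eps$, the
set $Y\cap \pinf X_\eps$ is closed and totally disconnected. So its
complement in $Y$ is connected and dense \cite[Chapter IV]{HW}. Hence $Y$
lies in the boundary of exactly one side of $\eps$. Orient $\eps$ towards
that side, and call that side $X_\eps ^+$. Following outgoing edges from some
vertex $v_0$, we either trace out an infinite ray in $\mathcal T$, or reach a
vertex with no outgoing edge.

Assume that we get a ray $\eps_1,\eps_2,\ldots$, and let $\xi\in Y$. If $\xi$
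were in $\pinf X^-_{\eps_n}$, it would lie in $\pinf X_{\eps_j}$ for all
$j\geq n$, contradicting Claim 1(a). So the geodesic ray to $\xi$ from a
basepoint in $X_{v_0}$ leaves each $X^-_{\eps_n}$, and therefore meets each
$X_{\eps_n}$. The $X_{\eps_n}$ leave every compact set. By Claim 1(a), the
rays to any two points of $Y$ come within distance $c$ of each other
arbitrarily far from the basepoint. By convexity of the metric, the two rays
coincide. So $Y$ is a single point, which is absurd.

We therefore reach a vertex $v$ with no outgoing edge. A ray from a point of
$X_v$ to a point of $Y$ lies in $X_\eps ^+$ for every edge $\eps$ at $v$, and
so it lies in $X_v$. Thus $Y\subset \pinf X_v$.

Suppose that $v$ is central, say $X_v=X(Q)$. Each cut edge partitions
$\Lambda (Q)$ into two open sets. Since $Y$ is connected, the rays from $1$
to the points of $Y$ all traverse the same cut edges. If there are infinitely
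many of these, $Y$ is a point. Otherwise $Y$ lies in a single $\Lambda (qR)$,
which is $1$-dimensional. Both are impossible. So $v$ is a marker vertex, and
$Y=\pinf X_v$ by invariance of domain.
\end{proof}

From now on, let $X'$ be the Davis complex of a second marked system
$(W',S')$, and let $f:\pinf X\rightarrow \pinf X'$ be a homeomorphism. We use
primes for objects attached to the second system, but keep the same names for
$t,u,e_i,x,y$ and the subgroups they generate. Put
$$\Sigma_0=\{t,u,e_1,e_2,e_3\},\qquad R_0=\langle t,u\rangle \times E.$$
Note that $X(R_0)$ and $X'(R_0)$ are the same metric space, and we identify
their boundaries. We call two cosets of $D$ {\it $r$-related} if they lie in
the same coset of $H_r$.

\vskip 5pt

\noindent {\bf Claim 3:} There is a bijection $f_*:W/D\rightarrow W'/D$ with
$f(\Lambda (\ell))=\Lambda (f_*\ell)$ for all $\ell\in W/D$. For each
$r\in \Sigma_0$, both $f_*$ and its inverse preserve $r$-relatedness.

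\begin{proof}
Suppose that the spheres of two distinct marker vertices intersect. By Claim
1(a), no marker vertex lies strictly between them. So they are joined to a
common central vertex by edges $\eps,\eps'$, and the spheres intersect in
$\pinf X_\eps \cap \pinf X_{\eps'}$. By Claim 1(b,c), this set is infinite
exactly when $\eps$ and $\eps'$ carry the same coset of the same $H_r$.

As $k(r)\geq 2$, Claim 2 now shows that the $\Lambda (gH_r)$, for
$r\in \Sigma$, are precisely the infinite sets which are intersections of two
distinct $2$-spheres in $\pinf X$. It also shows that $\Lambda (gH_r)$ lies
in exactly $k(r)$ such spheres. Since $k$ is injective, and agrees with $k'$
on $\Sigma_0$, the map $f$ matches up the sets $\Lambda (gH_r)$ in the two
boundaries, for each $r\in \Sigma_0$.

By Claim 1(c), the sets $\Lambda (gD)$ are precisely the non-empty sets of
the form $\Lambda (g_1H_t)\cap \Lambda (g_2H_u)$. So $f$ matches these up as
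well. By Claim 1(b), the set $\Lambda (gD)$ is contained in
$\Lambda (g_1H_r)$ if and only if $g_1H_r=gH_r$. It therefore determines each
coset $gH_r$, and also determines $gD=gH_t\cap gH_u$. The claim follows.
\end{proof}

\noindent {\bf Claim 4:} There is a bijection $\phi:W\rightarrow W'$ such
that $f_*(gD)=\phi (g)D$ and $\phi (gp)=\phi (g)p$, for all $g\in W$ and
$p\in R_0$.

\begin{proof}
We start by noting that for $r\in \Sigma_0$, the ordered pair $(gD,grD)$
determines $g$. Indeed, if $d\in D$ and $gdrD=grD$, then $rdr\in D$, which
forces $d=1$.

Now fix $a\in \{t,u\}$ and $e\in \{e_1,e_2,e_3\}$, so that $a$ and $e$
commute. Define an {\it $(a,e)$-square} to be a cyclic sequence
$(\ell_0,\ell_1,\ell_2,\ell_3)$ in $W/D$ whose consecutive terms are distinct
and are, in order, $a$-related, $e$-related, $a$-related and $e$-related. We
show that the $(a,e)$-squares are exactly the sequences
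\begin{equation}\label{square}
(gD,\ gaD,\ gaeD,\ geD), \qquad g\in W.
\end{equation}
These sequences are clearly squares. Conversely, given a square, we can write
$\ell_i=g_0h_1\cdots h_iD$, where
$$h_1,h_3\in H_a-D,\qquad h_2,h_4\in H_e-D,\qquad h_1h_2h_3h_4=1.$$
Write each $h_i$ in normal form in $D*\langle a\rangle$ or
$D*\langle e\rangle$, and concatenate. At each of the three junctions,
multiply the adjacent elements of $D$. If the result is trivial, delete it
and multiply the neighboring letters together in $R$. We obtain a word in
$R*D$ whose interior $D$-syllables are non-trivial, and whose $R$-syllables
are alternating products of at most four letters $a,e$.

Since this word represents the identity, some $R$-syllable is trivial. It
must be $aeae$, with one letter coming from each $h_i$. Hence
$$h_1=h\,a\,d_1,\quad h_2=d_1^{-1}e\,d_2,\quad h_3=d_2^{-1}a\,d_3,\quad
h_4=d_3^{-1}e\,h',$$
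where $d_i\in D$, $h\in H_a$ and $h'\in H_e$. Then $hh'=1$, so
$h\in H_a\cap H_e=D$. The square thus has the form (\ref{square}), with
$g=g_0h$.

By Claim 3, $f_*$ takes the $(a,e)$-squares of $W$ bijectively to those of
$W'$. So there is a bijection $\phi_{a,e}:W\rightarrow W'$ such that $f_*$
takes the square of $g$ to the square of $\phi_{a,e}(g)$. The element
$\phi_{a,e}(g)$ is determined by the image of the pair $(gD,gaD)$, so it does
not depend on $e$. It is also determined by the image of the pair $(gD,geD)$,
so it does not depend on $a$. Call it $\phi (g)$.

For $r\in \Sigma_0$, the map $f_*$ takes $(gD,grD)$ to
$(\phi (g)D,\phi (g)rD)$. Reversing the order of both pairs shows that
$\phi (gr)=\phi (g)r$. As $\Sigma_0$ generates $R_0$, we are done.
\end{proof}

After composing $f$ with the action of $\phi (1)^{-1}$, we may assume that
$\phi (1)=1$.

\vskip 5pt

\noindent {\bf Claim 5:} We have $\phi (B)\subset B'$, and
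$|\phi (b)|'/|b|\rightarrow 1$ as $b$ tends to infinity in $B$.

\begin{proof}
If $g\in g_0R$, then the ray from $g_0$ to either point of $\Lambda (gD)$
passes through the vertex $g$. So if a sequence $g_n$ in a single coset of
$R$ converges to $\xi\in \pinf X$, then the sets $\Lambda (g_nD)$ also
converge to $\xi$. The same is true in $X'$, and
$f(\Lambda (g_nD))=\Lambda (\phi (g_n)D)$. Considering convergent
subsequences of $\phi (g_n)$, we obtain:
\begin{itemize}
\item[$(*)$] if the $g_n$ lie in one coset of $R$, the $\phi (g_n)$ lie in
one coset of $R'$, and $g_n\rightarrow \xi\in \pinf X$, then
$\phi (g_n)\rightarrow f(\xi)$.
\end{itemize}
Given $\xi\in \Lambda (R_0)$, choose $p_n\in R_0$ converging to $\xi$.
Applying $(*)$ to the sequence $gp_n$, and using Claim 4, we get
\begin{equation}\label{equiv}
f(g\xi)=\phi (g)\xi \qquad \text{for all } g\in W,\ \xi\in \Lambda (R_0).
\end{equation}

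Now let $b\in B$. It fixes every $\xi\in \Lambda (E)$, so (\ref{equiv}) gives
$$\phi (b)\xi=f(b\xi)=f(\xi)=\xi.$$
Thus $\Lambda (\phi (b)R')$ meets $\Lambda (R')$, and Claim 1(b) gives
$\phi (b)\in R'=B'\times E$. Since $E$ acts faithfully on $\Lambda (E)$, the
$E$-coordinate of $\phi (b)$ is trivial. So $\phi (B)\subset B'$, and
$\phi (be)=\phi (b)e$ for all $e\in E$. In particular $(*)$ applies to
sequences in $R$, and $f(\Lambda (R))\subset \Lambda (R')$.

A ray in the product $X(B)\times X(E)$ makes a constant angle with the first
factor. This defines a continuous $B$-invariant function
$\theta:\Lambda (R)\rightarrow [0,\pi/2]$. If $b_ne_n\rightarrow \xi$, with
$b_n\in B$ and $e_n\in E$, then
$$\arctan \big(|e_n|/|b_n|\big)\rightarrow \theta (\xi).$$
Define $\theta'$ on $\Lambda (R')$ in the same way, and note that
$\theta'=\theta$ on $\Lambda (R_0)$. By (\ref{equiv}), we have
$\theta'\circ f=\theta$ on each of the sets $b\Lambda (R_0)$, for $b\in B$.
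The union of these sets is dense in $\Lambda (R)$, because the non-elementary
hyperbolic group $B$ acts minimally on its boundary. Hence
$\theta'\circ f=\theta$ on all of $\Lambda (R)$.

Finally, let $b_n$ tend to infinity in $B$, and choose $e_n\in E$ with
$|e_n|=\lceil |b_n|\rceil$. Pass to any subsequence along which $b_ne_n$
converges, say to $\xi$. Then $\theta (\xi)=\pi/4$. By $(*)$, the sequence
$\phi (b_n)e_n$ converges to $f(\xi)$, and $\theta'(f(\xi))=\pi/4$. As
$|e_n|'=|e_n|$, it follows that $|\phi (b_n)|'/|b_n|\rightarrow 1$ along this
subsequence. This proves the claim.
\end{proof}

We can now finish the proof of Theorem \ref{growth}. Let $\eta>0$ and
$\tau>h(X')$. By Claim 5, we have $|\phi (b)|'\leq (1+\eta)|b|$ for all but
finitely many $b\in B$. Since $\phi$ injects $B$ into $B'$, the series
$\sum_{b\in B}e^{-\tau (1+\eta)|b|}$ converges. Hence $h(X)\leq h(X')$. The
same argument applied to $f^{-1}$ gives the opposite inequality. \qed

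\begin{Rmk}
(1) The set $\Lambda (R)$ on its own is always the join of two Cantor sets,
and carries no information about growth. What does carry information is the
way in which the elements of $R$ converge to $\Lambda (R)$. The markers make
this visible, by placing a recognizable pair of points $\Lambda (gD)$ next to
each element $g$.

(2) The generators of $B_1$ are not required to be marked, and we make no
attempt to control $\phi$ on them. This is what leaves room to change the
Coxeter generating set of $B_1$, and it is the reason for using growth as the
invariant.
\end{Rmk}

\section{Non-rigidity and applications.}

To apply Theorem \ref{growth}, we need to compare growth rates of free
products. For a special subgroup $F$, put
$Z_F(\tau)=\sum_{g\in F}e^{-\tau |g|}$. The following formula is standard.

\begin{Lem}\label{free}
Let $B=F_1*\cdots *F_m$ be a free product of non-trivial special subgroups,
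and assume that each $Z_{F_j}(\tau)$ is finite. Then $Z_B(\tau)$ is finite if
and only if
$$\kappa (\tau):=\sum_{j=1}^m\Big(1-\frac{1}{Z_{F_j}(\tau)}\Big)<1.$$
\end{Lem}

\begin{proof}
The complex $X(B)$ is a tree of copies of the $X(F_j)$, glued at vertices. So
$|b|$ is the sum of the lengths of the syllables of $b$. Put
$\sigma_j=Z_{F_j}(\tau)-1$, and let $A$ be the matrix with $A_{ij}=\sigma_j$
for $i\neq j$, and with zeros on the diagonal. Grouping the elements of $B$
by their number of syllables, we see that $Z_B(\tau)$ is finite if and only
if $A$ has spectral radius less than one. The positive vector
$v_j=1/(1+\sigma_j)$ satisfies $(Av)_i=v_i+\kappa (\tau)-1$, and the lemma
follows.
\end{proof}

Where it is defined, $\kappa$ is continuous and strictly decreasing, and it
tends to zero at infinity. So if $\kappa (\tau_0)>1$ for some $\tau_0\geq 0$,
then $h(X)$ is the unique solution of $\kappa (\tau)=1$ with $\tau>\tau_0$. A
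factor of order two, whose generator has length $\lambda$, contributes
$1/(1+e^{\lambda \tau})$ to $\kappa$.

For both parts of Theorem \ref{main}, we take $\Sigma_1=\emptyset$. The group
$W$ in Definition \ref{marked} then depends only on the group $B_1$. Each
Coxeter generating set of $B_1$ gives a Coxeter generating set of this same
group $W$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
The dihedral group
$$F=\langle p,q\mid p^2,q^2,(pq)^6\rangle$$
has the Coxeter generating set $\{p,q\}$, whose Davis complex is a regular
$12$-gon. It also has the Coxeter generating set $\{p,qpq,(pq)^3\}$, of type
$A_2\times A_1$, whose Davis complex is a hexagonal prism. In the prism, the
distances from a vertex to the other eleven vertices are
$$1,\ 1,\ 1,\ \sqrt 2,\ \sqrt 2,\ \sqrt 3,\ \sqrt 3,\ 2,\ 2,\ 2,\ \sqrt 5.$$
In the $12$-gon, two of these distances equal $1$, two equal
$2\cos (\pi/12)>\sqrt 2$, and the other seven are at least
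$1+\sqrt 3>\sqrt 5$. So for every $\tau>0$, the value of $Z_F(\tau)$ is
strictly larger for the prism than for the $12$-gon.

Let $B_1$ be the free product of $N$ copies of $F$. For $0\leq j\leq N$, let
$S^j$ be the generating set of $W$ which uses the prism in $j$ of these
copies, and the $12$-gon in the others. The corresponding functions
$\kappa_j$ satisfy $\kappa_j(0)>1$, and
$\kappa_0(\tau)<\cdots <\kappa_N(\tau)$ for all $\tau>0$. So the growth rates
are pairwise distinct, and Theorem \ref{growth} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $F$ be the virtually free Coxeter group with generators
$s_1,s_2,s_3,s_4$, where
$$m(s_1,s_2)=2,\qquad m(s_2,s_3)=3,\qquad m(s_3,s_4)=2,$$
and all other labels are infinite. The element $w_0=s_2s_3s_2$ conjugates
$s_3$ to $s_2$. So replacing $s_4$ by $s_4'=w_0s_4w_0$ gives a second Coxeter
generating set, whose finite labels are
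$$m(s_1,s_2)=2,\qquad m(s_2,s_3)=3,\qquad m(s_2,s_4')=2.$$
Let $Z$ and $Z'$ denote the series $Z_F$ for these two systems. We will show
that $Z'(\tau)>Z(\tau)$ for all large $\tau$.

In the first system, the link of a vertex is a path through
$s_1,s_2,s_3,s_4$, with edges of lengths $\pi/2$, $2\pi/3$, $\pi/2$. For
distinct generators $p,q$, we therefore have $|pq|=\sqrt 2$, $\sqrt 3$ or
$2$, according as $m(p,q)=2$, $3$ or $\infty$. We also have $|w_0|=2$. Call
an element {\it short} if it has word length at most two, or equals $w_0$.

We claim that every other element $w$ has $|w|>\sqrt 5$. If $z$ is a
generator and $wz$ has greater word length than $w$, then $|wz|\geq |w|$. To
see this, reflect the part of the geodesic $[1,wz]$ lying beyond the wall
which separates $w$ from $wz$. So it is enough to treat the reduced words
$pqz\neq w_0$ and $w_0z$. We apply the CAT(0) law of cosines at the vertex
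$pq$ or $w_0$, to the angle between the geodesic to $1$ and the edge labelled
$z$:
\begin{itemize}
\item If $m(p,q)=2$, the angle is at least $\pi/4+2\pi/3>3\pi/4$. Hence
$|pqz|^2>5$. Passing to inverses, this also covers the case $m(q,z)=2$.
\item If $m(p,q)=3$, the angle is at least $\pi/6+\pi/2$. Hence
$|pqz|^2\geq 4+\sqrt 3$.
\item If $m(p,q)=\infty$ and $m(q,z)\neq 2$, the angle is at least $2\pi/3$.
Hence $|pqz|^2\geq 7$.
\item At $w_0$, the angle is at least $\pi/3+\pi/2$. Hence
$|w_0z|^2\geq 5+2\sqrt 3$.
\end{itemize}
This proves the claim.

The second system has the same number of labels of each kind. So its short
elements contribute at least as much to $Z'$ as those of the first system
contribute to $Z$. In addition, the vertices $1$ and $s_1s_2s_4'$ are
opposite corners of a $2\times 1$ rectangle made of two squares. So
$s_1s_2s_4'$, which is not short, is at distance at most $\sqrt 5$ from $1$.
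Whenever the series converge, we get
$$Z'(\tau)-Z(\tau)\ \geq \ e^{-\sqrt 5\, \tau}-\sum_{|w|>\sqrt 5}e^{-\tau |w|},$$
where the sum is taken in the first system. The distances $|w|$ form a
discrete set, so the sum is $O(e^{-\beta \tau})$ for some $\beta>\sqrt 5$.
Hence there is a $\tau_0$ such that $Z(\tau)<Z'(\tau)<\infty$ for all
$\tau\geq \tau_0$.

Choose an integer $n>1+e^{\tau_0}$, and let $B_1$ be the free product of $F$
with $n-2$ groups of order two. The two generating sets of $F$ give
$$\kappa (\tau)=\frac{n}{1+e^\tau}+1-\frac{1}{Z(\tau)},\qquad
\kappa'(\tau)=\frac{n}{1+e^\tau}+1-\frac{1}{Z'(\tau)}.$$
Both exceed $1$ at $\tau_0$, and $\kappa<\kappa'$ on $[\tau_0,\infty)$. So
the two growth rates differ. By Theorem \ref{growth}, the corresponding
generating sets $S,S'$ of $W$ have non-homeomorphic boundaries. They differ
only in that $s_4$ is replaced by its conjugate $s_4'$.
\end{proof}

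\begin{proof}[Proof of Theorem \ref{racg}]
Take $B_1=\langle s\rangle$ of order two, and $\Sigma_1=\{s\}$. The marked
system is right-angled. By Lemma \ref{free}, the growth rate $h(X_\lambda)$
is the positive solution of
$$\frac{2}{1+e^{\tau}}+\frac{1}{1+e^{\lambda \tau}}=1.$$
This solution is a strictly decreasing function of $\lambda$, so Theorem
\ref{growth} applies.
\end{proof}

For the rest of the paper, $(W,S)$ is the system just constructed. Let
$\Gamma$ be its presentation graph, in which two generators are adjacent when
they commute. It is the union of the $1$-skeleta of the copies of $L$,
together with the complete bipartite graph on
$$\Sigma=\{t,u,s\}\cup \{e_1,e_2,e_3\}.$$
We say that $C\subset S$ {\it separates} if $\Gamma-C$ is disconnected. The
first two corollaries come down to the following:

\begin{Lem}\label{graph}
(a) Let $C_1,C_2$ be disjoint subsets of $S$, each containing two
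non-adjacent vertices. If every vertex of $C_1$ is adjacent to every vertex
of $C_2$, then $C_1\cup C_2\subset \Sigma$.

(b) A subset $C\subset S$ does not separate if $C\subset \Sigma$, or if $C$
is a clique, or if $C$ is the join of a (possibly empty) clique with two
non-adjacent vertices.
\end{Lem}

\begin{proof}
A copy of $L$ meets the rest of $\Gamma$ only in its distinguished vertices.
These are at pairwise distance at least $3$ in $L$, and are pairwise
non-adjacent in $\Gamma$. So an induced $4$-cycle through any other vertex of
that copy would have to lie in the copy, and there are no such cycles. As $x$
and $y$ are adjacent only to non-distinguished vertices, every induced
$4$-cycle lies in $\Sigma$.

In (a), the two non-adjacent pairs form an induced $4$-cycle, and so they lie
in $\Sigma$. Each vertex of $C_1\cup C_2$ then has two neighbors in $\Sigma$.
But a vertex outside $\Sigma$ has at most one. This proves (a).

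In each case of (b), the vertices of $C$ lying in a given copy of $L$ either
span a cone, or are at most two in number. So the full subcomplex they span
does not separate $S^2$, and the graph $L-C$ is connected. Every vertex of
$\Gamma$ lies in some copy of $L$. If one of $x,y$ is not in $C$, then it
lies in all of the graphs $L-C$, and $\Gamma-C$ is connected. Otherwise
$C=\{x,y\}$, since $x$ and $y$ are non-adjacent and have no common neighbor.
In that case each $L-C$ meets the connected graph spanned by $\Sigma$, and
again $\Gamma-C$ is connected.
\end{proof}

Let us first check the assertion about splittings in Corollary \ref{small}.
Mihalik and Tschantz \cite{MT} proved that if a Coxeter group splits
non-trivially over a subgroup $K$, then there is a separating subset
$C\subset S$ such that $W_C$ is conjugate into $K$. Suppose that $K$ contains
no non-abelian free group. An irreducible right-angled Coxeter group with at
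least three generators does contain one. So $C$ is the join of a clique with
some number of non-adjacent pairs. If there are at least two pairs, then
$C\subset \Sigma$ by Lemma \ref{graph}(a). In every case, Lemma
\ref{graph}(b) shows that $C$ does not separate, a contradiction. In
particular $W$ does not split over a finite group. As $W$ is infinite, it is
one-ended by Stallings' theorem.

For Corollary \ref{lc}, we use the following result of Mihalik, Ruane and
Tschantz \cite{MRT}.

\vskip 5pt

\noindent {\bf Theorem:} Let $(W,S)$ be an irreducible, one-ended,
right-angled Coxeter system. Assume that no separating subset $C\subset S$ is
of either of the following types:
\begin{itemize}
\item ({\it product separator}) $C=C_1\sqcup C_2$, where $W_{C_1}$ and
$W_{C_2}$ are infinite and commute;
\item ({\it virtual factor separator}) there is a subset $C_1\subset C$, with
$W_{C_1}$ of finite index in $W_C$, and there are two non-adjacent generators
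which commute with $W_{C_1}$.
\end{itemize}
Then every CAT(0) space on which $W$ acts geometrically has locally connected
boundary.

\vskip 5pt

Our system is irreducible, since $x$ and $y$ are at distance at least $3$ in
$\Gamma$. A set $C$ of the first type lies in $\Sigma$ by Lemma
\ref{graph}(a), and so does not separate.

Now let $C$ be of the second type, with non-adjacent generators $z,z'$
commuting with $W_{C_1}$. If $W_C$ is finite, then $C$ is a clique, and does
not separate. Otherwise $C_1$ contains a non-adjacent pair $a,a'$, which is
necessarily disjoint from $\{z,z'\}$. Lemma \ref{graph}(a), applied to
$C_1-\{z,z'\}$ and $\{z,z'\}$, gives $C_1\subset \Sigma$. A vertex of $C-C_1$
is adjacent to every other vertex of $C$, for otherwise $W_C$ would contain
an infinite dihedral group meeting $W_{C_1}$ in a finite subgroup. Such a
vertex has the two neighbors $a,a'$ in $\Sigma$, and so lies in $\Sigma$.
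Hence $C\subset \Sigma$, and $C$ does not separate.

It follows that all boundaries of $W$ are locally connected. Together with
Theorem \ref{racg}, this proves Corollaries \ref{lc} and \ref{small}.

Finally, for Corollary \ref{cube}, let $\lambda$ be a positive integer. Cut
each box of $X_\lambda$ into unit cubes, by dividing the edges labelled $s$
into $\lambda$ equal parts. This makes $X_\lambda$ into a CAT(0) cube complex
on which $W$ acts geometrically, and does not change the metric. By Theorem
\ref{racg}, the boundaries of these cube complexes are pairwise
non-homeomorphic.

\end{document}
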